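\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}

\title{Uncomputability of the Capacity of the Two-Receiver Broadcast Channel and the Worst Case of Marton's Inner Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Marton's inner bound was recently shown to be strictly sub-optimal, by a computer-certified example with a gap of order $10^{-6}$. We prove that no computable expression can take its place: no algorithm approximates the sum-capacity of two-receiver discrete memoryless broadcast channels to within any fixed number of bits. The same holds for two-user interference channels. We also determine how much Marton's bound can lose. It always achieves $3/4$ of the sum-capacity, and this constant is optimal, even if the bound is applied to any fixed number of letters.
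\end{abstract}

\section{Introduction}

In Cover's broadcast channel $T(y,z|x)$ \cite{cover}, one sender conveys a message $M_1$ to receiver $Y$, a message $M_2$ to receiver $Z$, and a message $M_0$ to both; see \cite[Chapters 5 and 8]{ek}. All channels in this paper are memoryless with finite alphabets. The long-standing problem is to find a formula for the capacity region that, like Shannon's, can be evaluated from the transition probabilities. The leading candidate was the following.

\begin{theorem}[Marton \cite{marton}]
If $(U,V,W)\to X\to(Y,Z)$, then every nonnegative rate triple with
\begin{align*}
R_0&\le\min\{I(W;Y),I(W;Z)\},\\
R_0+R_1&\le I(U,W;Y),\qquad R_0+R_2\le I(V,W;Z),\\
R_0+R_1+R_2&\le\min\{I(W;Y),I(W;Z)\}+I(U;Y|W)+I(V;Z|W)-I(U;V|W)
\end{align*}
is achievable.
\end{theorem}

Gohari and Anantharam \cite{ga} bounded the alphabets of the auxiliaries, so this region can be computed to any accuracy. On the converse side, Nair and El Gamal \cite{ne} gave the UV outer bound. Geng, Gohari, Nair and Yu \cite{ggny} showed that the UV bound is not tight, and that Marton's sum-rate can be strictly super-additive on a product of two different channels. For the interference channel, Nair, Xia and Yazdanpanah \cite{nxy} showed that the Han--Kobayashi region is sub-optimal.

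In August 2026, Huang, Liu and Liu \cite{hll} disproved the optimality of Marton's region. Their channel has a sum-rate of about $0.3$ nats, and its two-letter Marton sum-rate is certified to exceed twice the one-letter value by at least $1.88\times10^{-6}$ nats. This is the strongest separation known to us. It leaves open whether the loss can be large, whether a bounded number of letters is enough, and whether some other formula gives the capacity.

Undecidability is known in neighboring settings, including channels with memory \cite{ep}, exact solvability of network coding on arbitrary networks \cite{li1}, and quantum channels \cite{bmz}. These results do not cover a classical memoryless channel with two receivers. Li \cite{li2} has described the broadcast capacity region by a first-order formula about random variables, but that description does not provide an algorithm.

\subsection*{Our Contributions}

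We prove two results.
\begin{enumerate}
\item No algorithm approximates the broadcast sum-capacity to within a constant (Theorem~\ref{thm:main}). Thus every computable inner bound, and every computable outer bound, misses it by arbitrarily many bits on some channels. This rules out any single-letter or finite-letter formula that optimizes information quantities over auxiliaries of computably bounded cardinality. The same proof covers the two-user interference channel.
\item The worst-case ratio of Marton's sum-rate to the sum-capacity is exactly $3/4$, and it remains $3/4$ for the $n$-letter bound, for every fixed $n$ (Theorem~\ref{thm:ratio}).
\end{enumerate}
The first result is a reduction from an undecidable problem on permutations, due to Bowen, Chapman, Lubotzky and Vidick \cite{bclv,bcv}. The second is independent of that work. No numerical computation is used.

Both constructions rest on one observation. If a receiver sees only a fresh random hash of an input variable, the sender can repeat that variable several times without losing rate. The cost of managing its interference is then paid only once. For the first result we arrange that every nearly optimal code must repeat its variables in pairs. These pairs define permutations of the time indices, and the channel tests relations among the permutations.

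Section~\ref{sec:tools} states the tools. Section~\ref{sec:unc} proves uncomputability, and Section~\ref{sec:ratio} determines the worst-case ratio. The longer proofs are in the appendices.

\subsection*{Notation and preliminaries}

Logarithms are to base two. We take $R_0=0$ and write $C_T$ for the sum-capacity. Marton's sum-rate and its symmetric relaxation are
\begin{align*}
M_T&=\max\big[\min\{I(W;Y),I(W;Z)\}+I(U;Y|W)+I(V;Z|W)-I(U;V|W)\big],\\
L_T&=\max\big[\tfrac12I(W;Y)+\tfrac12I(W;Z)+I(U;Y|W)+I(V;Z|W)-I(U;V|W)\big].
\end{align*}
Then $M_T\le L_T$ and $M_{T^{\otimes n}}\le nC_T$. By Fano's inequality, $M_{T^{\otimes n}}/n\to C_T$.

We write $\imath(A|\Omega)$ for the random variable $-\log P_{A|\Omega}(A|\Omega)$. We often use the fact that conditioning on a further variable $J$ changes an entropy or a mutual information by at most $H(J)$.

Channels given to algorithms have rational transition probabilities. A real function $B(T)$ is \emph{computable from above} if some algorithm, given $T$, lists rational numbers whose infimum is $B(T)$. Every computable function has this property.

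\section{Main Techniques}
\label{sec:tools}

\subsection{Random evaluations and rich families}

Our hashes are evaluations of polynomials at random points. If such a hash has small conditional entropy, then the whole polynomial can be decoded.

\begin{lemma}
\label{lem:hash}
Let $A$ be a random polynomial of degree less than $k$ over $\F_{2^\ell}$. Let $\lambda$ be uniform on $\F_{2^\ell}$ and independent of $(A,\Omega)$, and put $\eta=H(A(\lambda)|\Omega,\lambda)+\log(k+1)$. Then
\[
\E\min\{\imath(A|\Omega),\ell\}\le\eta,
\]
and $A$ can be estimated from $(\Omega,\lambda,A(\lambda))$ with error probability at most $2\eta/\ell+k2^{-\ell/2}$.
\end{lemma}

Appendix~\ref{app:lemmas} contains the proof.

In the rest of this section an integer $r$ tends to infinity, possibly along a subsequence, and $n=n(r)\ge1$ is arbitrary. All index sets have $O(n)$ elements, so a random subset has entropy $O(n)$. When we say that a random set has $o(n)$ elements, we refer to its expected size.

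Let $\ell=r^j$ for a fixed integer $j\ge2$. A \emph{family at scale $\ell$} is a tuple $x=(x_\sigma)_{\sigma\in\cS}$ of random variables, each with $2^{O(\ell)}$ possible values, together with weights $w_\sigma\in\{1,2\}$. For a possibly random set $K\subseteq\cS$, put
\[
w(K)=\sum_{\sigma\in K}w_\sigma,\qquad x_K=\big(K,(x_\sigma)_{\sigma\in K}\big).
\]
The family is \emph{rich} if
\[
H(x_K)\ge\ell\,\E w(K)-o(\ell n)
\]
uniformly over all random sets $K$, however they depend on $x$. Subfamilies of a rich family are rich.

We write $K\preceq K'$ for $x$ if $H(x_K|x_{K'})=o(\ell n)$. This relation is transitive. It is preserved by taking a bounded union of left-hand sides, and by changing either set in $o(n)$ elements. For a rich family,
\begin{equation}
K\preceq K'\quad\Longrightarrow\quad \ell\,\E w(K)\le H(x_{K'})+o(\ell n).
\label{eq:count}
\end{equation}

\subsection{From minimal interference to a matching}

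Let $|\cA|,|\cB|\ge2^{2r}$. Call $\Gamma:\cA\times\cB\to\{0,1\}^r$ \emph{mixing} if the following holds for all $\cA'\subseteq\cA$ and $\cB'\subseteq\cB$ of size $2^{2r}$ and all maps $z:\cB'\to\{0,1\}^r$: at most a fraction $2^{1-r}$ of the pairs $(\alpha,\beta)\in\cA'\times\cB'$ satisfy $\Gamma(\alpha,\beta)=z(\beta)$.

A uniformly random $\Gamma$ fails for a given $(\cA',\cB',z)$ with probability at most $\exp(-2^{3r}/3)$, by the Chernoff bound. There are at most $(|\cA||\cB|2^r)^{2^{2r}}$ such triples. Hence mixing functions exist for large $r$ when $\log|\cA|$ and $\log|\cB|$ are polynomial in $r$.

Call an index \emph{light} if its weight is $1$ and \emph{heavy} if its weight is $2$. For $s\in[0,1]$, let $Q_s\subseteq\cS$ contain each $\sigma$ independently with probability $1-2^{-sw_\sigma}$.

\begin{theorem}[Matching]
\label{thm:matching}
Let $x=(x_\sigma)_{\sigma\in\cS}$ be a rich family at scale $\ell$ whose members take values in a set of size $2^{3\ell}$. Let $b$ be a rich family at scale $m$, whose members we call seeds. Let $\nu$ be an at most two-to-one map from $\cS$ to the index set of $b$, and put $\pi_\sigma=\Gamma(x_\sigma,b_{\nu(\sigma)})$ with $\Gamma$ mixing. Suppose that $\Omega$ satisfies
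\begin{equation}
I(x;b,\Omega)=o(\ell n),\qquad I(b;x,\Omega)=o(mn),
\label{eq:indep}
\end{equation}
and that $Q_1$ is independent of $(x,b,\Omega)$. Then
\begin{equation}
I(x;b,\pi_{Q_1}|\Omega)\ge\tfrac7{24}\,r\,w(\cS)-o(rn).
\label{eq:leak}
\end{equation}
Suppose further that equality holds up to $o(rn)$. Then there is a map $p$, determined by $(x,\Omega)$, from all but $o(n)$ of the heavy indices to the light indices, such that
\begin{equation}
p^{-1}(K)\preceq K\ \text{ for }x,\qquad \nu(p^{-1}(K))\preceq\nu(K)\ \text{ for }b,
\label{eq:transfer}
\end{equation}
uniformly over all random sets $K$ of light indices, however they depend on $(x,b,\Omega)$.
\end{theorem}

The proof is in Appendix~\ref{app:matching}. To see the origin of the constant, pair each heavy index with a light one, and give both the same variable and the same seed. A pair has weight $3$. It reveals one $r$-bit value when it meets $Q_1$, which happens with probability $7/8$.

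\section{Uncomputability of the Capacity}
\label{sec:unc}

\subsection{An Undecidable Problem on Permutations}

\begin{theorem}[{\cite[Section 7]{bclv}, together with \cite[Theorem 1.1]{bcv}}]
\label{thm:bclv}
There is an algorithm that maps a Turing machine to a finite set $S$, a finite subset $\mathcal W$ of the free group on $S$, and a family $\mathcal D$ of subsets of $\mathcal W$, with the following property. The machine halts if and only if the free group has actions on finite sets in which the fraction of points $i$ with $\{\omega\in\mathcal W:\omega\text{ fixes }i\}\in\mathcal D$ is arbitrarily close to one.
\end{theorem}

In the language of \cite{bclv}, the subgroup test of the machine has sofic value one exactly when the machine halts. We have merged the finitely many challenges of positive probability into a single one.

We need a normal form. A \emph{permutation system} consists of a finite set $\cG$ of generators, a finite set $\cR$ of nonempty words $g_1\cdots g_L$, each made of distinct generators, and a nonempty family $\cP$ of subsets of $\cG$. Given permutations $(\phi_g)_{g\in\cG}$ of $[n]$, a point $i$ is \emph{good} if
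\[
\phi_{g_L}\cdots\phi_{g_1}(i)=i\ \text{ for all }g_1\cdots g_L\in\cR,
\qquad\text{and}\qquad \{g:\phi_g(i)=i\}\in\cP.
\]
Otherwise it is \emph{bad}. The system is \emph{satisfiable} if the fraction of bad points can be made arbitrarily small.

The data of Theorem~\ref{thm:bclv} give such a system. For $s\in S$ take generators $s,\bar s$ and the word $s\bar s$, and set $\bar{\bar s}=s$. Write each $\omega\in\mathcal W$ as $a_k\cdots a_1$ in these generators. Add generators $g_{\omega,1},\dots,g_{\omega,k},g_\omega$, and add the words $g_{\omega,j}\bar a_j$ and $g_{\omega,1}\cdots g_{\omega,k}g_\omega$. Let $\cP$ consist of the sets $P$ with $\{\omega:g_\omega\in P\}\in\mathcal D$.

Every action of the free group extends to an exact solution of these words. Conversely, the words force $\phi_{g_\omega}$ to agree with $\omega^{-1}$ outside a set whose size is at most a constant times the number of bad points. Hence \emph{the system is satisfiable if and only if the machine halts}. (If $\mathcal D$ is empty, use the unsatisfiable system $\cG=\cR=\{g\}$, $\cP=\{\emptyset\}$.)

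\subsection{From a Permutation System to a Broadcast Channel}

Fix a system. Implied constants may depend on it.

A \emph{type} gives each generator an in-color and an out-color from $\{0,1,2,3\}$. The two colors are either both zero, or nonzero and distinct. The set of generators with both colors zero must belong to $\cP$. A \emph{kind} is a pair $c=(g,\gamma)$ of a generator and a color.

A \emph{face} $f$ has a length $k_f$ and positions numbered modulo $k_f$. Some kinds are \emph{attached} to it, each with an out-position and an in-position. The faces are as follows.
\begin{itemize}
\item Each word $g_1\cdots g_L\in\cR$ gives a face of length $L$. Every kind $(g_j,\gamma)$ is attached, with out-position $j-1$ and in-position $j$.
\item Each generator $g$ gives a \emph{loop face} of length $1$. The kind $(g,0)$ is attached, with both positions $0$.
\item Each generator $g$ gives a \emph{padding face} of length $2$. The kinds $(g,\gamma)$ with $\gamma\ne0$ are attached, with out-position $0$ and in-position $1$.
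\end{itemize}
The padding faces ensure that the four kinds of a generator $g$ are attached to the same number $N_g$ of faces. Put $N=\sum_gN_g$.

Number the kinds and the faces, each from $1$, and for $r\ge2$ put $\ell_c=r^{c+1}$ and $m_f=r^{f+1}$. An input letter $X=(t,A,B,d)$ of the channel $T_r$ consists of:
\begin{itemize}
\item a type $t$;
\item for each kind $c$, an \emph{out-slot} and an \emph{in-slot}, each holding a polynomial of degree less than $3$ over $\F_{2^{\ell_c}}$ (these form $A$);
\item for each face $f$ and each of its positions, a \emph{seed}, which is a polynomial of degree less than $k_f$ over $\F_{2^{m_f}}$ (these form $B$);
\item for each attachment $(c,f)$ and each of the two slots of kind $c$, a \emph{dither} in $\F_{2^{r^2}}$ (these form $d$).
\end{itemize}
The out-slot of kind $(g,\gamma)$ is \emph{active} if $\gamma$ is the out-color of $g$ in $t$, and likewise for the in-slot.

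For each attachment fix a mixing function $\Gamma_{c,f}$, found by exhaustive search. We skip the finitely many $r$ for which this is impossible. For an attachment $(c,f)$ and an active slot of kind $c$, let $\pi$ be the value of $\Gamma_{c,f}$ on the polynomial in that slot and the seed in the corresponding position of $f$. For an inactive slot put $\pi=0$. We embed $\{0,1\}^r$ in $\F_{2^{r^2}}$.

Receiver $Y$ sees each out-slot polynomial evaluated at one random point, and each in-slot polynomial evaluated at two. Receiver $Z$ sees each seed evaluated at one random point. For each dither $d$, with its associated $\pi$, it also sees
\begin{equation}
d+\lambda\tau\pi.
\label{eq:dither}
\end{equation}
Here $\lambda\in\F_{2^{r^2}}$ is a random point, and $\tau$ is a bit that equals $1$ with probability $1/2$ for an out-slot and $3/4$ for an in-slot. All points are uniform, and all points and bits are independent. Each receiver's output includes its own points, and the output of $Z$ includes the bits $\tau$.

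The evaluations seen by $Y$ and $Z$ have total lengths
\[
h_Y=3\sum_c\ell_c,\qquad h_Z=\sum_fk_fm_f+2r^2\cdot\#\{\text{attachments}\}.
\]
Put
\[
R_r=h_Y+h_Z-\tfrac78Nr,\qquad c_0=36|\cG|+\sum_fk_f^2.
\]

\begin{theorem}[Reduction]
\label{thm:reduction}
If the system is satisfiable, then $C_{T_r}\ge R_r-c_0$ for every $r$. Otherwise there is $\eta>0$ such that $C_{T_r}\le R_r-\eta r$ for all large $r$. Both statements also hold for the interference channel in which sender 1 chooses $(t,A)$ and sender 2 chooses $(B,d)$.
\end{theorem}

\begin{proof}
Every code for the interference channel is a broadcast code. So it suffices to prove the lower bound for the interference channel and the upper bound for the broadcast channel. The upper bound is proved in Appendix~\ref{app:converse}.

Take permutations of $[n]$ with at most $\epsilon n$ bad points. We define an input distribution on $n$ letters. Call $(i,\phi_g(i))$ a $g$-edge. Give each loop the color $0$, and color the edges of each longer cycle with $1,2,3$ so that consecutive edges differ. At a good point these colors form a type. Give each bad point an arbitrary type. Now draw independent uniform polynomials and place them as follows.
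\begin{itemize}
\item For a $g$-edge $(i,\phi_g(i))$ of color $\gamma$, one polynomial fills the out-slot at $i$ and the in-slot at $\phi_g(i)$ of kind $(g,\gamma)$.
\item For a word $g_1\cdots g_L$ and a point $i$, one seed fills position $j$ at the letter $\phi_{g_j}\cdots\phi_{g_1}(i)$, for all $0\le j<L$.
\item For the padding face of $g$ and a point $i$, one seed fills position $0$ at $i$ and position $1$ at $\phi_g(i)$.
\end{itemize}
All remaining slots, seeds and dithers are independent and uniform. Then $X_1^n=(t,A)^n$ and $X_2^n=(B,d)^n$ are independent. Treating interference as noise on blocks of $n$ letters achieves the sum-rate $[I(X_1^n;Y^n)+I(X_2^n;Z^n)]/n$.

A polynomial with $k$ coefficients over $\F_{2^\ell}$ is evaluated at some number $j\le k$ of points. Its values at distinct points are independent and uniform. Coinciding points lose at most $j^2\ell2^{-\ell}\le jk$ bits on average. The dithers make the values \eqref{eq:dither} uniform and independent of the rest. So, given the points and bits, the entropies of the two receivers' evaluations sum to at least $n(h_Y+h_Z-c_0)$.

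Given $X_1^n$ as well, the evaluations at $Y$ are determined. Given $X_2^n$, those at $Z$ are determined by the values $\tau\pi$. Consider an edge with no bad endpoint and a face attached to its kind. Both ends carry the same polynomial and the same seed, hence the same $\pi$. At least one of the two bits $\tau$ equals $1$ with probability $7/8$. The values $\tau\pi$ therefore have conditional entropy at most $\frac78Nrn+O(\epsilon rn)$. The sum-rate is at least $R_r-c_0-O(\epsilon r)$, and we let $\epsilon\to0$.
\end{proof}

\subsection{No Computable Bound Is Tight}

\begin{theorem}[Uncomputability]
\label{thm:main}
If $B$ is computable from above, then
\[
\sup_T|B(T)-C_T|=\infty,
\]
where $T$ ranges over two-receiver broadcast channels with rational transition probabilities. In particular, there is no constant $\Delta$ for which an algorithm approximates $C_T$ to within $\Delta$ bits. The same holds for the sum-capacity of two-user interference channels, even when only one receiver suffers interference.
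\end{theorem}

\begin{proof}
Suppose $|B(T)-C_T|\le\Delta$ for all $T$, with $\Delta$ an integer. Given a Turing machine, construct its system and the channels $T_r$. Run the algorithm for $B$ on all $T_r$ in parallel, and stop when it lists a number below $R_r-c_0-\Delta$ for some $r$. By Theorem~\ref{thm:reduction}, this procedure stops if and only if the machine does not halt. This is impossible, since the set of non-halting machines is not recursively enumerable. The argument for the interference channel is identical, and there $Y$ depends only on the input of sender 1.
\end{proof}

Since $M_T$ is computable \cite{ga}, it follows that
\[
\sup_T\Big[C_T-\frac1{n(T)}M_{T^{\otimes n(T)}}\Big]=\infty
\]
for every computable choice $n(T)$ of the number of letters.

\section{The Worst Case of Marton's Inner Bound}
\label{sec:ratio}

Fix $k\ge2$ and let $h$ be large. Let $\cA=\cB$ be the set of polynomials of degree less than $k$ over $\F_{2^h}$. There is a set $\cE\subseteq\cA\times\cB$ with $|\cE|\ge2^{2kh-h-1}$ such that
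\begin{equation}
|\cE\cap(\cA'\times\cB')|\le6\cdot2^{-h}|\cA'||\cB'|+2kh(|\cA'|+|\cB'|)
\quad\text{for all }\cA'\subseteq\cA,\ \cB'\subseteq\cB.
\label{eq:sparse}
\end{equation}
Indeed, include each pair independently with probability $2^{-h}$. A binomial variable exceeds a number $t$ that is at least six times its mean with probability at most $2^{-t}$. So \eqref{eq:sparse} fails with probability at most $\sum_{i,j\ge1}2^{-kh(i+j)}=o(1)$. The size bound holds with probability $1-o(1)$ by Chebyshev's inequality.

The \emph{base channel} $T^\circ$ has input $X=(A,B)\in\cE$ and outputs $Y=(\lambda,A(\lambda))$ and $Z=(\lambda',B(\lambda'))$, with $\lambda,\lambda'$ independent and uniform.

\begin{proposition}
\label{prop:base}
For fixed $k$, we have $L_{T^\circ}\le\frac32h+O(\log h)$.
\end{proposition}

The proof is in Appendix~\ref{app:base}.

\begin{theorem}[Worst-case ratio]
\label{thm:ratio}
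Every two-receiver broadcast channel satisfies $M_T\ge\frac34C_T$. Conversely, for every $n\ge1$ and $\epsilon>0$ there is a channel $T$ with $C_T>0$ and
\[
\frac1jM_{T^{\otimes j}}\le\Big(\frac34+\epsilon\Big)C_T\qquad\text{for all }j\le n.
\]
Its alphabets depend only on $\epsilon$.
\end{theorem}

\begin{proof}
Let $(R_1,R_2)\ne(0,0)$ be achievable. By the UV bound \cite{ne}, some $(U,V,X)$ satisfies $R_1\le I(U;Y)$, $R_2\le I(V;Z)$ and
\[
R_1+R_2\le\min\{I(U;Y)+I(X;Z|U),\ I(V;Z)+I(X;Y|V)\}.
\]
We use randomized time division \cite{hp}. Let $J$ be an independent bit with mean $\theta=R_1/(R_1+R_2)$. If $J=1$, take $W=(1,V)$, $U'=X$ and $V'$ constant. If $J=0$, take $W=(0,U)$, $V'=X$ and $U'$ constant. The two branches of Marton's sum-rate for $(U',V',W)$ are
\begin{align*}
\theta[I(V;Z)+I(X;Y|V)]+(1-\theta)I(X;Z)&\ge R_2+\theta R_1,\\
\theta I(X;Y)+(1-\theta)[I(U;Y)+I(X;Z|U)]&\ge R_1+(1-\theta)R_2.
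\end{align*}
Both right-hand sides equal $R_1+R_2-R_1R_2/(R_1+R_2)$, which is at least $\frac34(R_1+R_2)$.

For the converse, let $T$ be $T^\circ$ followed by independent erasures of the two outputs, each with probability $1-\delta$, where $1/\delta\ge n$ is an integer. Let $j\le n$. Condition on the erasure pattern in each of $I(W;Y^j)$, $I(W;Z^j)$, $I(U;Y^j|W)$ and $I(V;Z^j|W)$. Each then equals $\delta$ times the sum of the $j$ corresponding one-letter quantities for $T^\circ$, up to an error of $O(n^3h\delta^2)$. Since $I(U;V|W)\ge j\delta I(U;V|W)$, we obtain
\[
\tfrac1jM_{T^{\otimes j}}\le\delta L_{T^\circ}+O(n^3h\delta^2).
\]

Now draw $(A,B)$ uniformly from $\cE$ and repeat it $q=k/\delta$ times. The number of evaluations that reach $Y$ has mean $k$ and variance at most $k$. The expected number of coinciding pairs among their points is at most $k^22^{-h}$. Hence $H(A|Y^q)\le h(\sqrt k+k^22^{-h})$, and the same bound holds for $H(B|Z^q)$. Marton's bound for $T^{\otimes q}$, with $U=A$, $V=B$ and $W$ constant, gives
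\[
C_T\ge\frac{H(A,B)-H(A|Y^q)-H(B|Z^q)}{q}\ge\delta h\big(2-O(k^{-1/2})\big)
\]
for large $h$. Choose $k$ large, then $h$ large, then $\delta$ small, and apply Proposition~\ref{prop:base}.
\end{proof}

\section{Concluding Remarks}

Marton's bound can lose up to a quarter of the sum-capacity and no more, and no computable replacement is tight even to within a constant. Our channels have large alphabets, which in Section~\ref{sec:unc} grow with the Turing machine. The results therefore do not address the binary-input question raised in \cite{hll}. We also do not know whether a single finite channel can satisfy $M_{T^{\otimes n}}<nC_T$ for all $n$, or whether some computable inner bound guarantees more than $3/4$ of the sum-capacity.

\section{Bibliographic Remarks}

The strict sub-optimality of Marton's bound is due to \cite{hll}; our constructions do not use that example. The undecidability comes entirely from \cite{bclv,bcv}, which build on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{mip}. The quantity $L_T$ is a case of the $\lambda$-sum-rate studied in \cite{ggny}.

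Polynomial evaluation is a standard form of universal hashing \cite{cw}, and mixing functions are a variant of two-source extractors \cite{cg}. Differentiating an entropy along a growing random set is the device behind area theorems for erasure channels \cite{akt}. The differential inequality in Appendix~\ref{app:matching} is modeled on the proof of the $1-1/e$ bound for submodular functions in \cite{ccpv}. Lemma~\ref{lem:dictator} is an easy extremal case of AND testing \cite{flmm}, and its last step is a qualitative form of the Friedgut--Kalai--Naor theorem \cite{fkn}.

\appendices

\section{Three Lemmas}
\label{app:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:hash}]
Fix values of $A$ and $\Omega$, and write $\imath=\imath(A|\Omega)$. Any other polynomial agrees with $A$ at $\lambda$ with probability at most $k2^{-\ell}$. So the probability of the observed value given $(\Omega,\lambda)$, averaged over $\lambda$, is at most
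\[
2^{-\imath}+k2^{-\ell}\le(k+1)2^{-\min\{\imath,\ell\}}.
\]
Jensen's inequality gives the first claim. Markov's inequality then gives $\Pr(\imath>\ell/2)\le2\eta/\ell$. If $\imath\le\ell/2$, then $A$ lies in a list of at most $2^{\ell/2}$ polynomials determined by $\Omega$. Another member of the list agrees with $A$ at $\lambda$ with probability at most $k2^{-\ell/2}$.
\end{proof}

We say that $x$ is \emph{listed} by $\Omega$ on the event $\imath(x|\Omega)\le2r$. On this event, $2r$ bits describe $x$ to someone who knows $\Omega$.

\begin{lemma}
\label{lem:mix}
Let $x\in\cA$ and $b\in\cB$ be random variables, and let $\pi=\Gamma(x,b)$ with $\Gamma$ mixing. For every $\Omega$ and every event $J$,
\[
\Pr(J)\,I(x;b,\pi|\Omega,J)\ge r\Pr(J,\text{ and neither $x$ nor $b$ is listed by }\Omega)-4.
\]
\end{lemma}

\begin{proof}
By averaging we may assume that $\Omega$ is constant. Put $\theta=\Pr(J)>0$. Let $F$ be the set of triples $(\alpha,\beta,z)$ with $\Gamma(\alpha,\beta)=z$ and $\Pr(x=\alpha),\Pr(b=\beta)<2^{-2r}$.

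A sub-probability vector with entries at most $2^{-2r}$ is dominated by a mixture of uniform distributions on sets of size $2^{2r}$. The law of $\pi$ given $b$ is a mixture of functions of $b$. So $F$ has probability at most $2^{1-r}$ under $P_x\times P_{b\pi}$, and at most $\theta^{-2}2^{1-r}$ under $P_{x|J}\times P_{b\pi|J}$. Data processing for relative entropy gives
\[
I(x;b,\pi|J)\ge\Pr\big((x,b,\pi)\in F\,\big|\,J\big)\big(r-1-2\log\tfrac1\theta\big)-1.
\]
Multiply by $\theta$ and use $\theta\log\frac1\theta\le1$.
\end{proof}

\begin{lemma}
\label{lem:dictator}
Let $a$ range over a fixed compact subset of $(\frac12,1)$. Let $\xi$ be a vector of independent bits, each either light with mean $a$ or heavy with mean $a^2$, and let $\xi'$ be an independent copy. Suppose that a $\{0,1\}$-valued function $F$ satisfies
\[
\E F(\xi)=a+o(1),\qquad \Pr[F(\xi\wedge\xi')\ne F(\xi)F(\xi')]=o(1).
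\]
Then $\Pr[F(\xi)\ne\xi_i]=o(1)$ for some light $i$, regardless of the number of bits.
\end{lemma}

\begin{proof}
Let $\chi_i$ be $\xi_i$ normalized to mean zero and variance one, and expand $F(\xi)=\sum_Sc_S\prod_{i\in S}\chi_i$. If $\xi_i$ has mean $a_i$, its squared correlation with $\xi_i\xi_i'$ is $\rho_i=a_i/(1+a_i)$. Expand $F(\xi\wedge\xi')$ in the corresponding basis for $\xi\wedge\xi'$. By Cauchy--Schwarz, the squared correlation of $F(\xi)$ and $F(\xi\wedge\xi')$ is at most
\[
\sum_{S\ne\emptyset}c_S^2\prod_{i\in S}\rho_i\Big/\sum_{S\ne\emptyset}c_S^2.
\]
By hypothesis, this squared correlation is $a/(1+a)+o(1)$. The product of the $\rho_i$ equals $a/(1+a)$ when $S$ is a light singleton. For every other nonempty $S$ it is smaller by a fixed amount. Hence $F-\E F$ is within $o(1)$ in $L^2$ of $\sum_{i\text{ light}}c_i\chi_i$, whose variance is $a(1-a)+o(1)$.

Let $c_1$ be the coefficient of largest absolute value in this sum, and let $R$ be the sum of the other terms. The fourth moment of $R$ is bounded. So every subsequence has a further subsequence along which $a$, $c_1$, and the law and variance of $R$ converge. If $c_1\to0$, the central limit theorem gives $F-\E F$ a nondegenerate Gaussian limit, which is impossible for a two-valued variable. A sum of two independent nonconstant variables is not two-valued either, so $\operatorname{Var}R\to0$. Thus $F$ is close to a function of $\xi_1$, and hence to $\xi_1$ or $1-\xi_1$. Its mean excludes the second case.
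\end{proof}

\section{Proof of Theorem \ref{thm:matching}}
\label{app:matching}

Write $w=w(\cS)$, $b_\sigma=b_{\nu(\sigma)}$ and $\zeta_\sigma=(b_\sigma,\pi_\sigma)$. All sets $Q_s$ are independent of $(x,b,\Omega)$. For a fixed $S\subseteq\cS$, define
\[
D(S)=\{\sigma:x_\sigma\text{ is listed by }(x_S,\Omega)\},\qquad
D'(S)=\{\sigma:b_\sigma\text{ is listed by }(\zeta_S,\Omega)\}.
\]
Both sets contain $S$. Describing the listed variables, the sets involved and all the $\pi_\sigma$ takes $O(rn)$ bits, which is negligible at both scales. By \eqref{eq:indep}, the cost of removing $\Omega$ from the conditioning is also negligible. Hence, uniformly in $s$,
\begin{equation}
D(Q_s)\preceq Q_s\ \text{ for }x,\qquad \nu(D'(Q_s))\preceq\nu(Q_s)\ \text{ for }b.
\label{eq:closure}
\end{equation}

If $K$ is the set of seeds listed by $(x_S,\Omega)$, then $H(b_K)\le I(b;x,\Omega)+O(rn)=o(mn)$. By richness, $K$ has $o(n)$ elements. In the same way, only $o(n)$ of the $x_\sigma$ are listed by $(\zeta_S,\Omega)$. So the quantities
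\[
\epsilon_\sigma(S)=\Pr\big(b_\sigma\text{ is listed by }(x_S,\Omega)\big)+\Pr\big(x_\sigma\text{ is listed by }(\zeta_S,\Omega)\big)
\]
satisfy $\sum_\sigma\epsilon_\sigma(S)=o(n)$, uniformly in $S$. Finally, put
\[
u(s)=\E w\big(\cS\setminus D(Q_s)\big),\qquad
v(s)=\E w\big(D(Q_s)\setminus D'(Q_s)\big),\qquad
\Phi(s)=3\ln2\int_0^su.
\]
Every set function $\Psi$ satisfies
\begin{equation}
\frac{d}{ds}\E\Psi(Q_s)=\ln2\sum_\sigma w_\sigma\,\E\big[\Psi(Q_s\cup\{\sigma\})-\Psi(Q_s)\big].
\label{eq:derivative}
\end{equation}

\emph{Step 1: each unlisted variable costs $r$ bits.}
Take $\Psi(S)=I(x_S;\zeta_S|\Omega)$. The chain rule gives two expressions for its increment:
\begin{align*}
\Psi(S\cup\{\sigma\})-\Psi(S)
&=I(x_\sigma;\zeta_S,\zeta_\sigma|x_S,\Omega)+I(x_S;\zeta_\sigma|\zeta_S,\Omega)\\
&=I(x_\sigma;\zeta_S|x_S,\Omega)+I(x_S,x_\sigma;\zeta_\sigma|\zeta_S,\Omega).
\end{align*}
Let $J$ be the event $\sigma\notin D(S)$. Conditioning on its indicator changes the first expression by at most $2$. The two expressions remain equal given $J$, and also given $J^c$. Using the first on $J$ and the second on $J^c$, we find that the increment is at least
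\[
\Pr(J)\,I(x_\sigma;\zeta_\sigma|x_S,\Omega,J)+\Pr(J^c)\,I(x_\sigma;\zeta_\sigma|\zeta_S,\Omega,J^c)-2.
\]
By Lemma~\ref{lem:mix}, this is at least
\[
r\Pr(\sigma\notin D(S))+r\Pr\big(\sigma\in D(S)\setminus D'(S)\big)-r\epsilon_\sigma(S)-10.
\]
Integrating \eqref{eq:derivative} gives
\begin{equation}
I(x;b,\pi_{Q_1}|\Omega)\ge\E\Psi(Q_1)\ge\frac r3\Phi(1)+r\ln2\int_0^1v-o(rn).
\label{eq:step1}
\end{equation}

\emph{Step 2: a differential inequality.}
We have $H(x_\sigma|x_S,\Omega)\le3\ell\Pr(\sigma\notin D(S))+2r+1$. Apply \eqref{eq:derivative} to the set function $H(x_S|\Omega)$ and use \eqref{eq:indep}. This gives the right-hand inequality in
\begin{equation}
w-u(s)-o(n)\le\frac1\ell H(x_{Q_s})\le\Phi(s)+o(n).
\label{eq:sandwich}
\end{equation}
The left-hand inequality follows from \eqref{eq:count} and \eqref{eq:closure}. So $e(s)=\Phi(s)+u(s)-w$ is at least $-o(n)$, uniformly in $s$. Since $\Phi'=3\ln2\,(w-\Phi+e)$ and $\Phi(0)=0$,
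\begin{equation}
\Phi(s)=w(1-8^{-s})+3\ln2\int_0^s8^{t-s}e(t)\,dt.
\label{eq:ode}
\end{equation}
Thus $\Phi(1)\ge\frac78w-o(n)$, and \eqref{eq:step1} yields \eqref{eq:leak}.

\emph{Step 3: the case of equality.}
Suppose that \eqref{eq:leak} is tight up to $o(rn)$. Then \eqref{eq:step1} and \eqref{eq:ode} give $\int_0^1(|e|+v)=o(n)$. Fix $s_0\in(0,\frac12)$. Choose $s\in[s_0/2,s_0]$, depending on $r$, such that $|e(s)|+|e(2s)|+v(s)=o(n)$. For $t\in\{s,2s\}$, \eqref{eq:sandwich} and \eqref{eq:ode} give
\begin{equation}
\E w(D(Q_t))=w(1-8^{-t})+o(n),\qquad \frac1\ell H(x_{Q_t})=w(1-8^{-t})+o(n).
\label{eq:tight}
\end{equation}
Put $a=2^{-s}$. Let $Q,Q'$ be independent copies of $Q_s$, so that $Q\cup Q'$ has the law of $Q_{2s}$. The set $K=D(Q)\cap D(Q')$ satisfies $K\preceq Q$ and $K\preceq Q'$. By richness and the submodularity of entropy,
\begin{equation}
\E w(K)\le\frac1\ell\big[H(x_Q)+H(x_{Q'})-H(x_{Q\cup Q'})\big]+o(n)=w(1-a^3)^2+o(n).
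\label{eq:intersection}
\end{equation}
Let $\mu_\sigma=\Pr(\sigma\notin D(Q)\,|\,x,\Omega)$. The left side of \eqref{eq:intersection} equals $\sum_\sigma w_\sigma\E(1-\mu_\sigma)^2$, while $\sum_\sigma w_\sigma\E(1-\mu_\sigma)=w(1-a^3)+o(n)$. Therefore
\begin{equation}
\sum_\sigma\E(\mu_\sigma-a^3)^2=o(n).
\label{eq:mean}
\end{equation}
By \eqref{eq:tight} and \eqref{eq:intersection}, each of the sets $D(Q)\cup D(Q')$ and $D(Q\cup Q')$ has expected weight at least $w(1-a^6)-o(n)$. Their union is $\preceq Q\cup Q'$, so by \eqref{eq:count} it has expected weight at most $w(1-a^6)+o(n)$. Hence
\begin{equation}
D(Q\cup Q')=D(Q)\cup D(Q')\quad\text{up to $o(n)$ elements}.
\label{eq:union}
\end{equation}

Fix a value of $(x,\Omega)$ and a heavy index $\sigma$. Encode a set $S\not\ni\sigma$ by the bits $\xi_i=\mathbf 1\{i\notin S\}$ for $i\ne\sigma$, and put $F(\xi)=\mathbf 1\{\sigma\notin D(S)\}$. Unions of sets correspond to $\wedge$. For $S=Q\setminus\{\sigma\}$, the mean of $F$ is $\mu_\sigma/a^2$. The event $\sigma\notin Q\cup Q'$ has probability $a^4\ge\frac14$. By \eqref{eq:mean}, \eqref{eq:union} and Markov's inequality, the hypotheses of Lemma~\ref{lem:dictator} hold, with a common $o(1)$, for all but $o(n)$ heavy indices $\sigma$.

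Let $p(\sigma)$ be the light index that the lemma provides. Then $p^{-1}(Q)\subseteq D(Q)$ up to $o(n)$ elements. Since $v(s)=o(n)$, the same holds with $D'(Q)$ in place of $D(Q)$. By \eqref{eq:closure},
\begin{equation}
p^{-1}(Q)\preceq Q\ \text{ for }x,\qquad \nu(p^{-1}(Q))\preceq\nu(Q)\ \text{ for }b.
\label{eq:randomtransfer}
\end{equation}

\emph{Step 4: arbitrary sets.}
Let $K$ be any random set of light indices. Fix an integer $q$, depending only on $s_0$, with $a^q\le s_0$. Take independent copies $Q^0,\dots,Q^q$ of $Q_s$, independent of $(x,b,\Omega,K)$, and put
\[
S^j=(Q^j\cap K)\cup(Q^0\setminus K),\qquad 1\le j\le q.
\]
Given $(x,b,\Omega,K)$, each $S^j$ has the law of $Q_s$. So \eqref{eq:randomtransfer} applies to each $S^j$, with an error that does not depend on $K$.

All the $S^j$ lie in $K\cup Q^0$, and $Q^0$ has $O(s_0n)$ elements on average. The sets $p^{-1}(S^j)$ cover $p^{-1}(K)$ except for $O(a^qn)=O(s_0n)$ elements on average. Consequently
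\[
H(x_{p^{-1}(K)}|x_K)\le O(s_0\ell n)+o(\ell n),
\]
uniformly in $K$, where the $O$-constant does not depend on $s_0$. The same argument applies to $b$ at scale $m$. This holds for each fixed $s_0$, so letting $s_0\to0$ slowly enough with $r$ proves \eqref{eq:transfer}.\hfill$\square$

\section{Proof of the Upper Bound in Theorem \ref{thm:reduction}}
\label{app:converse}

Suppose that $C_{T_r}\ge R_r-o(r)$ along an infinite sequence of $r$. We show that the system is satisfiable.

By Fano's inequality, for each such $r$ there is a code of some length $n$, with independent messages, such that $I(M_1;Y^n)+I(M_2;Z^n)\ge nR_r-o(rn)$. Write $Y^n=(\Lambda_1,y)$ and $Z^n=(\Lambda_2,z)$, where $\Lambda_1,\Lambda_2$ collect the random points and bits, and $y,z$ collect the evaluations. Then
\begin{equation}
[nh_Y-H(y|\Lambda_1)]+[nh_Z-H(z|\Lambda_2)]+H(y|M_1,\Lambda_1)+H(z|M_2,\Lambda_2)\le\tfrac78Nrn+o(rn).
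\label{eq:budget}
\end{equation}
All four terms on the left are nonnegative. Since $(M_1,\Lambda_1)$ and $(M_2,\Lambda_2)$ are independent,
\begin{equation}
I(M_1,Y^n;M_2,Z^n)\le H(y|M_1,\Lambda_1)+H(z|M_2,\Lambda_2)\le\tfrac78Nrn+o(rn).
\label{eq:views}
\end{equation}

\emph{Step 1: decoding the polynomials.}
Apply Lemma~\ref{lem:hash} to the evaluations in $y$ one at a time, with $\Omega$ consisting of $M_1$ and the earlier points and values. By the chain rule and \eqref{eq:budget}, the quantities $\eta$ sum to $O(rn)$. Every field has at least $2^{r^2}$ elements. So $(M_1,Y^n)$ determines an estimate $x$ of the slot polynomials that has $o(n)$ errors.

Treat $z$ in the same way, taking all seed evaluations first. This gives an estimate $b$ of the seeds that has $o(n)$ errors and does not use the bits $\tau$. Next add all the bits $\tau$ to $\Omega$, and regard \eqref{eq:dither} as a polynomial in $\lambda$ of degree less than $2$. Then $(M_2,Z^n)$ determines the values $\tau\pi$ with $o(n)$ errors.

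From now on, let $\pi$ be computed from the types $t^n$ and the estimates $(x,b)$, in place of the true polynomials. This changes $o(n)$ of its values, each of $r$ bits. So $\Sigma=(b,\tau,\tau\pi)$ satisfies $H(\Sigma|M_2,Z^n)=o(rn)$, and \eqref{eq:views} gives
\begin{equation}
I(x;\Sigma)\le\tfrac78Nrn+o(rn).
\label{eq:clean}
\end{equation}
The bits $\tau$ are independent of $(t^n,x,b)$.

Give out-slots and seeds weight $1$, and in-slots weight $2$. For any random set $K$ of slots of kind $c$,
\[
H(y|\Lambda_1)\le H(A_K)+nh_Y-\ell_c\E w(K).
\]
By \eqref{eq:budget}, the true polynomials of kind $c$ form a rich family at scale $\ell_c$. So do their estimates $x^c$, which differ from them in $o(n)$ places. Likewise, the estimates $b^f$ of the seeds of a face $f$ form a rich family at scale $m_f$.

\emph{Step 2: fixing the types.}
Define the defect of a family $x$ at scale $\ell$ as $\sup_K[\E w(K)-H(x_K)/\ell]/n$. It is nonnegative. Let $\delta(t^n)$ be the sum of the defects of all the $x^c$ and $b^f$, given a value of $t^n$. Since $H(t^n)=O(n)$, we have $\E\delta(t^n)=o(1)$, and \eqref{eq:clean} also holds conditionally on $t^n$.

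Choose $\theta_r\to\infty$ with $\theta_r\E\delta(t^n)\to0$. For some value of $t^n$, the conditional value of $I(x;\Sigma)/(rn)$ plus $\theta_r\delta(t^n)$ is at most $\frac78N+o(1)$. We condition on this value from now on. The types are then fixed, all the families are rich, \eqref{eq:clean} holds, and the bits $\tau$ keep their law and are independent of $(x,b)$.

\emph{Step 3: equality for every attachment.}
Let $\Sigma^f$ be the part of $\Sigma$ that belongs to the face $f$, and put $\Omega_{c,f}=(x^{<c},\Sigma^{<f})$. By the chain rule,
\begin{equation}
I(x;\Sigma)=\sum_{c,f}I(x^c;\Sigma^f|\Omega_{c,f}).
\label{eq:chain}
\end{equation}
Consecutive scales differ by a factor $r$, so
\begin{align*}
I(x^c;b^f,\Omega_{c,f})&\le H(x^{<c})+I(x;\Sigma)=o(\ell_cn),\\
I(b^f;x^c,\Omega_{c,f})&\le H(\Sigma^{<f})+I(x;\Sigma)=o(m_fn).
\end{align*}
Let $\cS_c$ be the set of active slots of kind $c$. For an attachment $(c,f)$, the slots in $\cS_c$ with $\tau=1$ form a copy of $Q_1$ that is independent of $(x,b,\Omega_{c,f})$. By Theorem~\ref{thm:matching}, the $(c,f)$ term of \eqref{eq:chain} is at least $\frac7{24}rw(\cS_c)-o(rn)$.

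Each letter has one active out-slot and one active in-slot for each generator. So the weights $w(\cS_c)$, summed over all attachments, total $3Nn$. The lower bounds therefore add up to the upper bound \eqref{eq:clean}, and each of them is tight. For every attachment we obtain a map $p_{c,f}$, from active in-slots to active out-slots of kind $c$, that satisfies \eqref{eq:transfer}.

\emph{Step 4: the maps define permutations.}
Let $p$ and $p'$ be two such maps for the same kind $c$, possibly equal. For a random set $K$ of active out-slots, $K\cup p^{-1}(K)\cup p'^{-1}(K)\preceq K$ and $H(x_K)\le3\ell_c\E|K|+O(n)$. In-slots have weight $2$, so \eqref{eq:count} gives
\begin{equation}
\E|p^{-1}(K)\cup p'^{-1}(K)|\le\E|K|+o(n).
\label{eq:expansion}
\end{equation}

First take $p'=p$, and let $K$ consist of the out-slots with at least two preimages. Then $|K|\le\frac12|p^{-1}(K)|$, so $p^{-1}(K)$ has $o(n)$ elements. Thus $p$ is injective outside $o(n)$ slots. Every kind is attached to some face, so every kind has at most $o(n)$ more active in-slots than active out-slots. Over the four kinds of a generator, both counts sum to $n$. Hence the two counts agree up to $o(n)$ for each kind.

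Next let $K$ contain each active out-slot independently with probability $\frac12$. An in-slot on which both maps are defined lies in $p^{-1}(K)\cup p'^{-1}(K)$ with probability $\frac12$ if they agree there, and $\frac34$ if they do not. By \eqref{eq:expansion}, $p$ and $p'$ agree outside $o(n)$ slots.

Combining the four kinds of each generator $g$, we obtain a random permutation $\phi_g$ of $[n]$ with the following property. For all but $o(n)$ letters $i$, the in-color of $g$ at $\phi_g(i)$ equals its out-color $\gamma$ at $i$, and every $p_{c,f}$ with $c=(g,\gamma)$ sends the in-slot at $\phi_g(i)$ to the out-slot at $i$.

\emph{Step 5: almost all points are good.}
Let $f$ be the face of a word $g_1\cdots g_L$, and put $\psi=\phi_{g_L}\cdots\phi_{g_1}$. For a random set $K\subseteq[n]$, let $K^{(j)}$ be the set of seeds of $f$ in position $j$ at the letters of $K$. Split $K$ according to the out-color of $g_j$ and apply \eqref{eq:transfer}. This gives
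\[
(\phi_{g_j}K)^{(j)}\preceq K^{(j-1)}\quad\text{for }b^f.
\]
Choose $K$ so that $K\cap\psi K=\emptyset$ and $K$ contains at least a third of the points moved by $\psi$. This is possible because every cycle of length at least two is $3$-colorable. Consider the $L+1$ sets
\[
K^{(0)},\quad(\phi_{g_1}K)^{(1)},\quad\dots,\quad(\phi_{g_{L-1}}\cdots\phi_{g_1}K)^{(L-1)},\quad(\psi K)^{(0)}.
\]
They are disjoint, and each is $\preceq K^{(0)}$. A seed has $Lm_f$ bits, so \eqref{eq:count} gives $(L+1)\E|K|\le L\,\E|K|+o(n)$. Hence $\psi$ moves $o(n)$ points.

Apply the same argument to the loop face of $g$, with $K$ chosen among the letters where $g$ has both colors zero. It shows that $\phi_g$ fixes all but $o(n)$ of these letters. At every other letter the two colors of $g$ differ, so by Step 4 only $o(n)$ of those letters are fixed. Thus, for all but $o(n)$ letters $i$, the set $\{g:\phi_g(i)=i\}$ is the member of $\cP$ prescribed by the type of $i$.

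The expected fraction of bad points tends to zero, so the system is satisfiable.\hfill$\square$

\section{Proof of Proposition \ref{prop:base}}
\label{app:base}

Write $y=A(\lambda)$ and $z=B(\lambda')$. Entropies of $y$ and $z$ are conditioned on the evaluation points, so they are at most $h$. Conditioning on $W$ gives $L_{T^\circ}\le h+\sup F$, where the supremum is over the laws of $(U,V,X)$ and
\[
F=\tfrac12H(y)+\tfrac12H(z)-H(y|U)-H(z|V)-I(U;V).
\]
Put $a=\imath(A)$, $b=\imath(B)$, $a'=\imath(A|U)$, $b'=\imath(B|V)$ and $\mu=\min\{a,b,h\}$.

Given that $\min\{\lceil a\rceil,h\}=j$ and given $\lambda$, the variable $y$ takes at most $2^j$ values. This fact and Lemma~\ref{lem:hash} give
\begin{equation}
H(y)\le\E\min\{a,h\}+O(\log h),\qquad H(y|U)\ge\E\min\{a',h\}-O(1).
\label{eq:hy}
\end{equation}
The corresponding bounds hold for $z$.

To bound $I(U;V)$ from below, define
\[
\psi(u,v)=\sum_{(\alpha,\beta)\in\cE}P_{A|U}(\alpha|u)P_{B|V}(\beta|v)
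\min\Big\{\frac1{P_A(\alpha)},\frac1{P_B(\beta)},2^h\Big\}.
\]
Its mean under $P_U\times P_V$ is
\[
\sum_{(\alpha,\beta)\in\cE}\min\{P_A(\alpha),\,P_B(\beta),\,2^hP_A(\alpha)P_B(\beta)\}.
\]
For $0\le i\le kh$, let $\cA_i$ be the set of $\alpha$ with $\min\{\lfloor-\log P_A(\alpha)\rfloor,kh\}=i$, and define $\cB_j$ similarly. Then $|\cA_i|\le2^{i+1}$, and $P_A\le2^{-i}$ on $\cA_i$. By \eqref{eq:sparse}, each rectangle $\cA_i\times\cB_j$ contributes at most $24+8kh$ to the mean. So the mean is $O(h^3)$.

Under the true joint law, the term indexed by $(A,B)$ shows that $\psi(U,V)\ge2^{\mu-a'-b'}$. The Donsker--Varadhan inequality, applied to $\log(1+\psi)$, gives
\begin{equation}
I(U;V)\ge\E(\mu-a'-b')_+-O(\log h).
\label{eq:dv}
\end{equation}
Since $\mu\le h$, we have $\min\{a',h\}+\min\{b',h\}+(\mu-a'-b')_+\ge\mu$. Combining this with \eqref{eq:hy} and \eqref{eq:dv},
\[
F\le\E\big[\tfrac12\min\{a,h\}+\tfrac12\min\{b,h\}-\mu\big]+O(\log h)\le\tfrac12h+O(\log h).
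\]
This proves the proposition.\hfill$\square$

\end{document}
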